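\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{introtheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\cC}{\mathcal C}
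\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Reconstructing Finitely Generated Rings via Their Prime Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1986, Wiegand characterized the partially ordered set of prime ideals of $\ZZ[x]$, and found that it is shared by all two-dimensional finitely generated domains of positive characteristic. We show that from dimension three on, the opposite happens. Every order isomorphism between the spectra of normal finitely generated domains of dimension at least three comes from a ring isomorphism (after perfection, in positive characteristic). We also confirm Wiegand's conjecture that there is only one spectrum in dimension two. This completes the classification of normal finitely generated domains by their spectra.

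The proof works on arbitrarily small open sets, and applies over fields as well as over $\ZZ$. In particular, it shows that a normal variety of dimension at least two over any field of characteristic zero, affine or not, is determined by its Zariski topology, as conjectured by Koll\'ar.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and Motivation}
Around 1950, Kaplansky asked which partially ordered sets occur as the prime spectra of noetherian rings (see the survey \cite{WW}). In \cite{Wi}, Wiegand gives axioms for the spectrum of $\ZZ[x]$, and they show that this spectrum forgets nearly everything about the ring. Below, \textit{finitely generated} means finitely generated as a $\ZZ$-algebra.

\begin{fact}[\cite{Wi}]\label{F: wiegand intro}
If $R$ is a two-dimensional finitely generated domain of positive characteristic, then $\Spec R$ is order isomorphic to $\Spec\ZZ[x]$.
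\end{fact}

Wiegand conjectured that the same holds in characteristic zero. For larger rings very little has been known. For instance, he asks in \cite{WiQ} whether all two-dimensional affine domains over $\QQ$ have the same spectrum. The general problem is the following.

\begin{question}\label{Q: main}
Let $R$ and $S$ be domains, each of finite type over $\ZZ$ or over a field. When are $\Spec R$ and $\Spec S$ order isomorphic, and what are the isomorphisms?
\end{question}

An order isomorphism of noetherian spectra is the same thing as a homeomorphism. So Question \ref{Q: main} is the affine and arithmetic counterpart of the problem studied for projective varieties by Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS}.

\subsection{Main Results}
Three kinds of homeomorphisms do not come from ring isomorphisms:
\begin{enumerate}
\item Those in low dimension, as in Fact \ref{F: wiegand intro}.
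\item Normalization maps that happen to be bijective.
\item Purely inseparable maps in positive characteristic.
\end{enumerate}
We show that there are no further sources. Write $R^{\perf}$ for the perfection of a domain $R$ of positive characteristic, and put $R^{\perf}=R$ in characteristic zero.

\begin{introtheorem}\label{T: rings}
Let $R$ and $S$ be finitely generated domains.
\begin{enumerate}
\item If $R$ and $S$ are normal and $\dim R\geq 3$, then every order isomorphism $\Spec R\to\Spec S$ is induced by a ring isomorphism $R^{\perf}\to S^{\perf}$. The latter is unique in characteristic zero, and unique up to a power of Frobenius otherwise.
\item If $\dim R=\dim S\leq 2$, then $\Spec R$ and $\Spec S$ are order isomorphic.
\end{enumerate}
\end{introtheorem}

For example, when $n\geq 2$ the ordered set $\Spec\ZZ[x_1,\dots,x_n]$ has the same automorphism group as the ring $\ZZ[x_1,\dots,x_n]$. Part (2) is Wiegand's conjecture, and its proof is short. The substance of the paper is part (1), which is a case of a statement about schemes.

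\begin{definition}\label{D: large}
A field is \textit{locally finite} if it is algebraic over a finite field. Let $X$ be an integral separated scheme of finite type over $\ZZ$ or over a field.
\begin{enumerate}
\item $X$ is \textit{arithmetic} if the base is $\ZZ$ or a locally finite field, and \textit{geometric} otherwise.
\item $X$ is \textit{large} if it is arithmetic of dimension at least $3$, or geometric of dimension at least $2$.
\item $\widehat X$ is the normalization of $X$ in the perfect closure of its function field.
\end{enumerate}
\end{definition}

\begin{introtheorem}\label{T: schemes}
Let $X$ and $Y$ be integral separated schemes, each of finite type over $\ZZ$ or over some field. Assume that $X$ is large. Then every homeomorphism $\Phi:X\to Y$ of Zariski topological spaces lifts to an isomorphism of schemes $\widehat X\to\widehat Y$. The lift is unique in characteristic zero, and unique up to a power of Frobenius otherwise.
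\end{introtheorem}

In particular, the question from \cite{WiQ} has a negative answer: two normal affine surfaces over $\QQ$ are homeomorphic only if they are isomorphic.

\subsection{The role of relics}
Our strategy has a parallel in the work of Castle and Hasson \cite{CH}, which builds on Zilber's theorem on Jacobians \cite{Zi}. A \textit{relic} of an algebraically closed field is a structure whose relations are constructible, and it is \textit{full} if it defines all constructible relations. The principle of \cite{CH} is that a map is algebraic, up to a field isomorphism, as soon as it is an isomorphism of one full relic. The relic defines a copy of the field, the map carries this copy to the other side, and the image can only be the ground field there \cite[Lemma 2.3]{CH}. Thus one needs to control only finitely many constructible relations.

The relic we use is formed by the fibers of four functions $x$, $y$, $x+y$ and $x/y$. Its fullness is visible by hand, so we do not need the Restricted Trichotomy on which \cite{CH} relies. There are, however, two obstacles.

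The first is to show that the image of this relic under $\Phi$ is algebraic at all, that is, that the fibers of a function go to the fibers of a function. Over uncountable fields this follows from the disjointness of the fibers. Over countable fields disjointness is not enough, by examples of Bogomolov, Pirutka and Silberstein \cite{BPS}. We look instead at the fibers over \textit{roots of unity}. Any finite number of them lie in a single set $\{f^n=1\}$, while the zero set of $f^n$ does not depend on $n$. This gives a gluing property which can be stated topologically. In Section \ref{S: linked} we use generalized Jacobians to show that the gluing property is always explained by a function.

The second obstacle is that finitely generated rings lead to varieties over global fields. Their closed points are Galois orbits, so we do not get an isomorphism of relics in the usual sense. Section \ref{S: relic} proves an analogue of \cite[Lemma 2.3]{CH} for our relic at the level of Galois orbits. No knowledge of model theory is needed to read it.

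\subsection{Relation to other work}
The main theorem of \cite{KLOS} (see also \cite{Ko}) is Theorem \ref{T: schemes} for normal projective varieties in characteristic zero, in three cases: dimension at least $4$; dimension at least $3$ over finitely generated fields; and dimension at least $2$ over uncountable fields. Koll\'ar conjectured that in characteristic zero, dimension $2$ always suffices and projectivity is unnecessary \cite[Conjecture 3]{Ko}. We return to this in Corollary \ref{C: kollar}. Castle and O'Gorman \cite{CO} were the first to apply full relics to the problem. They prove the existence of the lift for quasi-projective varieties over uncountable algebraically closed fields of any characteristic. These results do not apply to affine varieties over countable fields, or to any finitely generated ring of positive dimension.

Starting from pencils is an idea of \cite{KLOS}. Our gluing property is a variant of Koll\'ar's \textit{linkage of divisors}, and the theorems of Hilbert and N\'eron already play a part in \cite{Ko}. The identification of the transported field goes back to Borel and Tits \cite{BT}. Cases of Wiegand's conjecture, including finitely generated birational extensions of $\ZZ[x]$, were known before; see \cite{LW,WW}.

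\section{The Setting}

\begin{assumption}
\textbf{Until Section \ref{S: two}, $X$ and $Y$ are integral separated schemes of dimension at least $2$, each of finite type over $\ZZ$ or over a field, and $\Phi:X\to Y$ is a homeomorphism.}
\end{assumption}

So $X$ is either flat over $\ZZ$, or a \textit{variety} over a field, which we call $k$. If $Y$ is a variety, we call its ground field $l$. The function fields are $K$ and $L$, and their perfect closures are $\bK$ and $\bL$. An element of one of these fields, or of a residue field, is \textit{constant} if it is algebraic over the image of the base ring.

A \textit{prime divisor} is an irreducible closed set of codimension one, and a \textit{divisor} is a finite, possibly empty, union of these. Both notions are topological. \textit{Almost all} means all but finitely many, and $\cP\doteq\cQ$ means that the sets $\cP$ and $\cQ$ differ by finitely many elements. To \textit{shrink} is to replace $X$ by a dense open set $U$, and $Y$ by $\Phi(U)$. This loses only finitely many prime divisors. We use generic flatness, and the constructibility results of \cite[\S 9]{EGA}, freely.

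\begin{lemma}\label{L: affine}
If $X$ is regular and affine, then $\Phi^{-1}(V)$ is affine for each affine open $V\subset Y$. In particular, we can always shrink so that $X$ and $Y$ are both regular and affine.
\end{lemma}
\begin{proof}
The complement of a non-empty affine open subset of $Y$ is a divisor. The complement of a divisor in a regular affine scheme is affine, since the divisor is Cartier. For the last statement, first make $X$ regular and affine, and then do the same for $Y$.
\end{proof}

\begin{lemma}\label{L: vertical}
Suppose $Y$ is normal. Let $Y\to S$ be a dominant morphism of integral schemes of finite type over the base, and let $D\subset Y$ be a closed set dominating $S$. Then $D$ meets almost all of the prime divisors that do not dominate $S$.
\end{lemma}
\begin{proof}
Replace $S$ by its normalization in the relative algebraic closure of its function field in $L$. The generic fiber is now geometrically irreducible. After passing to a dense open subset of $S$, the map $Y\to S$ is flat with irreducible fibers, and $D\to S$ is onto. Suppose the generic point of a prime divisor $P$ lies over a non-generic point $s$. By flatness it has codimension $0$ in $Y_s$. So $P$ contains $Y_s$, which meets $D$.
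\end{proof}

\begin{notation}
For a prime divisor $D\subset X$, let $\operatorname{Val}(D)$ be the finite set of valuations of $\bK$ given by the prime divisors above $D$ in the normalization of $X$. For almost all $D$, the scheme $X$ is normal at the generic point of $D$, so there is just one such valuation. For these $D$, we say that $f\in\bK$ is \textit{constant} (resp.\ \textit{a root of unity}) \textit{on $D$} if $f$ lies in the valuation ring and its residue is constant (resp.\ a root of unity).
\begin{itemize}
\item $\cT(f)$ is the set of prime divisors on which $f$ is a root of unity.
\item If $X$ is a variety, $\cF(f)$ is the set of prime divisors on which $f$ is constant.
\item If $X$ is flat over $\ZZ$, $\cV(X)$ is the set of \textit{vertical} prime divisors, meaning those of positive characteristic. The others are \textit{horizontal}.
\end{itemize}
\end{notation}

\begin{definition}
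A \textit{pencil} on a variety is a set $\cF(f)$ with $f$ non-constant. If $X$ is flat over $\ZZ$, its only \textit{pencil} is $\cV(X)$.
\end{definition}

\begin{lemma}\label{L: pencils}
\begin{enumerate}
\item Let $\cP$ be a pencil on a variety $X$. After shrinking, the members of $\cP$ are exactly the non-empty closed fibers of a dominant morphism from $X$ to a regular projective curve.
\item On a variety, non-constant functions $f,g$ satisfy $\cF(f)\doteq\cF(g)$ if they are algebraically dependent over $k$. Otherwise $\cF(f)\cap\cF(g)$ is finite. If $X$ is flat over $\ZZ$ and $g$ is non-constant, then $\cV(X)\cap\cT(g)$ is finite.
\item Let $\cP$ be any pencil, and replace $X$ by a sufficiently small affine open set. Then the members of $\cP$ are pairwise disjoint and cover the closed points. Moreover, there is a non-zero non-unit $f\in\cO(X)$ such that $\cT(f)$ is an infinite subset of $\cP$, and such that $\cT(f)\doteq\cP$ if $X$ is arithmetic.
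\end{enumerate}
\end{lemma}
\begin{proof}
Taking powers, we may assume that all the functions lie in $K$.

(1) If $\cP=\cF(f)$, take the curve whose function field is the algebraic closure of $k(f)$ in $K$. The generic fiber is geometrically irreducible, so almost all closed fibers are irreducible.

(2) Dependent functions give the same curve in (1). In the other two cases, the map $(f,g)$ to $\mathbb A^2_k$, or the map $g$ to $\mathbb A^1_\ZZ$, is flat on a dense open set. There it sends no prime divisor to a closed point.

(3) If $X$ is flat over $\ZZ$, make it smooth over $\ZZ$, and let $f$ be a prime number which is not a unit. If $\cP=\cF(f_0)$, make $X$ normal and $f_0$ regular, and apply (1). Let $f=q(f_0)$, where $q$ is the minimal polynomial over $k$ of the value of $f_0$ at some closed point. Then $f$ takes almost all values in $\bar k$, which gives the claims about $\cT(f)$.
\end{proof}

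\section{Specialization}

We recall the arithmetic input. See \cite[Chapter 13]{FJ} for (1), and \cite[Chapters 2 and 6]{LaD} for (2) and (3).

\begin{fact}\label{F: arithmetic}
Let $F$ be an infinite finitely generated field.
\begin{enumerate}
\item (Hilbert) If $u$ is a non-constant regular function on an integral curve over $F$, then for infinitely many $a\in F$ the set $u^{-1}(a)$ is a single point. If $F$ is $\QQ$ or $\mathbb F_p(s)$, one can take $a$ in $\ZZ$ or $\mathbb F_p[s]$, respectively.
\item (Mordell--Weil--N\'eron) The $F$-points of an abelian variety over $F$ form a finitely generated group.
\item Every subgroup of $F^\times$ of finite rank is finitely generated.
\end{enumerate}
\end{fact}

No separability is needed in (1), since purely inseparable maps of normal curves are injective. Part (2) of the next lemma is N\'eron's specialization theorem \cite[Chapter 9]{LaD} for semiabelian schemes, and we include his argument.

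\begin{lemma}\label{L: neron}
Let $S$ be a regular integral affine curve over an infinite finitely generated field, and let $\cJ\to S$ be an extension of an abelian scheme by a torus. For a closed point $c\in S$, let $N_c\leq\cJ(S)$ be the group of sections vanishing at $c$.
\begin{enumerate}
\item Each $N_c$ is finitely generated.
\item Let $\Gamma\leq\cJ(S)$ be finitely generated, and let $\Delta_1,\dots,\Delta_r$ be integral curves, finite over $S$. Then there are infinitely many $c$ such that $\Gamma\cap N_c$ is finite and each $\Delta_i$ has exactly one point above $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function field $F$ of $S$ is finitely generated. Let $S'\to S$ be a connected finite \'etale cover splitting the torus.

(1) By Fact \ref{F: arithmetic}(2), it is enough to treat the sections of the torus lying in $N_c$. These are tuples of units on $S'$ which equal $1$ at a given point. Such a unit is determined by its orders at the finitely many points at infinity of $S'$.

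(2) Let $\Gamma'$ consist of the elements of $\cJ(F)$ having a positive multiple in $\Gamma$. It has finite rank, so it is finitely generated by Fact \ref{F: arithmetic}(2) and (3). After removing finitely many points of $S$, we have $\Gamma'\leq\cJ(S)$. Fix a prime $q$ invertible on $S$, and representatives $\gamma_1,\dots,\gamma_m$ for $\Gamma'/q\Gamma'$. Each scheme $[q]^{-1}(\gamma_j)$ is finite \'etale over $S$.

Choose an integral curve $\tilde S$, finite over $S$, which maps over $S$ onto each $\Delta_i$ and onto each component of each $[q]^{-1}(\gamma_j)$. Apply Fact \ref{F: arithmetic}(1) to the pullback to $\tilde S$ of a non-constant function on $S$. We get infinitely many $c$ with a single preimage in $\tilde S$, and hence in each of these curves. For such $c$, a component of $[q]^{-1}(\gamma_j)$ with a $\kappa(c)$-rational point above $c$ has degree one, so it is a section.

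Now let $x\in\Gamma'\cap N_c$, and write $x=\gamma_j+qy$ with $y\in\Gamma'$. Then $-y(c)$ is a $\kappa(c)$-rational point of $[q]^{-1}(\gamma_j)$. So there is a section $z$ with $qz=\gamma_j$ and $z(c)=-y(c)$. Hence $x=q(y+z)$ with $y+z\in\Gamma'\cap N_c$. Thus $\Gamma'\cap N_c$ is finitely generated and $q$-divisible, so it is finite.
\end{proof}

\section{Linked Pairs}\label{S: linked}

This section produces functions on $Y$ from the topology of $X$.

\begin{definition}
Let $D$ and $T$ be disjoint divisors in an integral noetherian scheme. The pair $(D,T)$ is \textit{linked} if for every affine open set $U$, and all disjoint non-empty closed sets $Z,W\subset U$, there is a divisor $E\subset U$ such that
$$E\cap Z=D\cap Z\quad\text{and}\quad E\cap(W\cup T)=\emptyset.$$
\end{definition}

A linked pair stays linked if we discard components of $T$. In an affine scheme it also stays linked after localizing at a multiplicative set, because any $U,Z,W$ in the localization come from data of the same kind defined after inverting a single element.

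\begin{lemma}\label{L: linked}
Suppose $X$ is regular and affine, and $f\in\cO(X)$ is neither zero nor a root of unity. Then for every $n\geq1$ the pair $(\Phi\{f=0\},\Phi\{f^n=1\})$ is linked in $Y$.
\end{lemma}
\begin{proof}
By Lemma \ref{L: affine}, we may work with an affine open set $U\subset X$ and disjoint non-empty closed sets $Z,W\subset U$. Choose $e\in\cO(U)$ equal to $1$ on $Z$ and to $0$ on $W$. The function $1+e(f^n-1)$ equals $f^n$ on $Z$, and equals $1$ on $W\cup\{f^n=1\}$. Let $E$ be its zero set.
\end{proof}

The main point is a converse.

\begin{proposition}\label{P: converse}
Let $V$ be a normal affine surface over a field $l$ which is not locally finite. Let $t\in\cO(V)$ be non-constant, and let $V_\eta$ be the generic fiber of $t:V\to\mathbb A^1$. Suppose $(D,T)$ is linked in $V$, and both $D$ and $T$ meet $V_\eta$. Then there is $g\in\cO(V_\eta)$ which has zero set $D\cap V_\eta$ and equals $1$ on $T\cap V_\eta$.
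\end{proposition}
\begin{proof}
We start with a reduction.

\begin{claim}
We may assume that $l$ is infinite and finitely generated.
\end{claim}
\begin{proof}
Descend $V,t,D,T$ to an infinite finitely generated subfield $l_0$. A function $g$ that works over $l_0$ also works over $l$, so we need only check that the pair is linked over $l_0$. Given $U,Z,W$ over $l_0$, there is a suitable curve $E\subset U\otimes l$. Spread it out over a finitely generated $l_0$-subalgebra $A\subset l$. The fibers over a dense open subset of $\Spec A$ are again divisors with the required intersections. So we may take $E$ to be defined over a finite extension of $l_0$. The image of this $E$ in $U$ is as required, since $Z,W,D,T$ are defined over $l_0$.
\end{proof}

Let $F$ be the algebraic closure of $l(t)$ in $l(V)$, and let $C$ be the regular projective curve over $F$ containing $V_\eta$. We may assume that $C$ is smooth and geometrically connected, and that its points in $T$ are separable over $F$. Indeed, this becomes true after normalizing $V$ in $l(V)F'$, for a suitable finite purely inseparable extension $F'/F$. That operation changes neither the topology nor the affine open sets, and at the end we can replace $g$ by a $p$-power.

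Now spread out. We get a regular affine curve $S$ over $l$ with function field $F$, and a smooth projective family $\cC\to S$ of geometrically connected curves with generic fiber $C$. Let $\Delta_1,\dots,\Delta_r$ be the closures of the points of $C$ which lie in $D$ or outside $V_\eta$. Let $U$ be the complement in $\cC$ of the $\Delta_i$ of the second kind. After removing finitely many fibers of $t$, we have the following:
\begin{itemize}
\item $U$ is an affine open subset of $V$, and $D\cap U$ is the union of the $\Delta_i$ of the first kind.
\item $T\cap U$, which we now call $T$, is finite \'etale over $S$.
\item $T,\Delta_1,\dots,\Delta_r$ are pairwise disjoint.
\end{itemize}

Let $\cJ\to S$ be the generalized Jacobian, which classifies line bundles of degree zero on the fibers of $\cC$ with a trivialization along $T$. It is an extension of the Jacobian by the torus $(\operatorname{Res}_{T/S}\mathbb G_m)/\mathbb G_m$ \cite[Chapters 8 and 9]{BLR}. A Cartier divisor $G$ on $\cC$ of relative degree zero, with support disjoint from $T$, has a class $[G]\in\cJ(S)$. This class vanishes exactly when $G|_C$ is the divisor of a function equal to $1$ on $T\cap C$. Let $\Gamma_0$ be the finitely generated group of classes of degree zero combinations of the $\Delta_i$.

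Call a closed point of $S$ \textit{inert} if each $\Delta_i$ has exactly one point above it. We use Lemma \ref{L: neron} to choose three distinct inert points. First choose any inert point $a$. The group $\Gamma=\Gamma_0+N_a$ is finitely generated. Then choose $b$ and $c$ so that $\Gamma\cap N_b$ and $\Gamma\cap N_c$ are finite. Apply the definition of a linked pair to
$$W=U_a\cup U_b,\qquad Z=U_c,$$
and let $\bar E$ be the closure in $\cC$ of the resulting divisor. It is disjoint from $T$, so it contains no fiber.

For $s\in\{a,b,c\}$, the set $\bar E\cap\cC_s$ is contained in $\bigcup\Delta_i$, and each $\Delta_i\cap\cC_s$ is a single point. So there are an integer $n>0$ and integers $m_{i,s}\geq0$ such that
$$G_s=n\bar E-\sum_i m_{i,s}\Delta_i$$
restricts to the zero divisor on $\cC_s$. Thus $[G_s]\in N_s$. The three classes $[G_s]$ agree modulo $\Gamma_0$, so they all lie in $\Gamma$. By the choice of $b$ and $c$, the classes $[G_b]$ and $[G_c]$ are torsion. Hence a positive multiple of
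$$G_b-G_c=\sum_i(m_{i,c}-m_{i,b})\Delta_i$$
restricts on $C$ to the divisor of a function $g$ equal to $1$ on $T\cap C$. Finally, if $\Delta_i\subset D$, then $m_{i,b}=0$ because $E$ misses $W$, and $m_{i,c}>0$ because $E\cap Z=D\cap Z$. So $g$ is regular on $V_\eta$ and has the required zero set.
\end{proof}

\begin{corollary}\label{C: torsion}
Suppose $X$ and $Y$ are regular and affine, and $Y$ is large. Let $Y_0=Y$ if $Y$ is a variety, and $Y_0=Y\otimes\QQ$ otherwise. Let $f\in\cO(X)$ be non-zero, and suppose $\Phi\{f=0\}$ meets $Y_0$. Then some non-constant $g\in L$ is a root of unity on almost all of those members of $\Phi\cT(f)$ that meet $Y_0$.
\end{corollary}
\begin{proof}
The scheme $Y_0$ is a large variety, say of dimension $d$ over $l$. Put $D=\Phi\{f=0\}\cap Y_0$. Choose $t_1,\dots,t_{d-1}\in\cO(Y_0)$ such that $D$ dominates $\mathbb A^{d-1}$ under $(t_1,\dots,t_{d-1})$. The members of $\Phi\cT(f)$ are disjoint from $D$. So by Lemma \ref{L: vertical}, almost all of those meeting $Y_0$ dominate $\mathbb A^{d-1}$. List the dominant ones as $P_1,P_2,\dots$. We may assume that the list is infinite.

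Let $V$ be the generic fiber of $(t_1,\dots,t_{d-2})$. It is a normal affine surface over $l(t_1,\dots,t_{d-2})$, and this field is not locally finite because $Y_0$ is large. Let $V_\eta$ be the generic fiber of $t_{d-1}$ on $V$. Each $P_j$ gives a closed point of the curve $V_\eta$. Let $H_m$ be the group of units on $V_\eta\setminus D$ which equal $1$ at $P_1,\dots,P_m$.

Each union $P_1\cup\dots\cup P_m$ lies in some $\Phi\{f^n=1\}$. So $H_m$ is non-trivial, by Lemma \ref{L: linked} and Proposition \ref{P: converse}. An element of $H_1$ is determined by its orders at the finitely many points at infinity of $V_\eta\setminus D$, so $H_1$ is free abelian of finite rank. The ranks of $H_1\geq H_2\geq\cdots$ are therefore constant from some $m_0$ on. Take $1\neq g\in H_{m_0}$. Then $g$ is non-constant, and every $H_m$ contains a positive power of $g$. So $g$ is a root of unity on every $P_m$.
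\end{proof}

\section{Preservation of Pencils}

We first treat the case where the target is a variety.

\begin{proposition}\label{P: pencils}
Suppose $Y$ is a large variety, and let $\cP$ be a pencil on $X$. Then $\Phi\cP\doteq\cQ$ for some pencil $\cQ$ on $Y$. Moreover, if $X$ is arithmetic, then so is $Y$.
\end{proposition}
\begin{proof}
Shrink so that Lemmas \ref{L: affine} and \ref{L: pencils}(3) apply, and take $f$ as in the latter. By Corollary \ref{C: torsion}, some non-constant $g$ is a root of unity on almost all members of $\Phi\cT(f)$. Shrink again, so that the members of $\cF(g)$ are the non-empty closed fibers of a morphism $\pi$ from $Y$ to a curve.

Infinitely many of these fibers belong to $\Phi\cP$. The members of $\Phi\cP$ are pairwise disjoint, so the image under $\pi$ of any one of them omits infinitely many points. Being irreducible and constructible, this image is a point. So every member of $\Phi\cP$ is a fiber. Since the members cover the closed points, every non-empty closed fiber occurs. Thus $\Phi\cP=\cF(g)$.

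If $X$ is arithmetic, then $g$ is a root of unity on almost all of its own fibers. So almost all elements of $\bar l$ are roots of unity, and $l$ is locally finite.
\end{proof}

Over $\ZZ$ there is a new difficulty. The divisors on which $g$ is a root of unity already cover the closed points of an open set, so a subfamily of them might imitate the vertical divisors. We rule this out by looking at how cyclotomic divisors intersect.

\begin{proposition}\label{P: mixed}
If $X$ and $Y$ are large and flat over $\ZZ$, then $\Phi\cV(X)\doteq\cV(Y)$.
\end{proposition}
\begin{proof}
Let $\cS=\Phi\cV(X)$. By symmetry, it is enough to show that almost all members of $\cS$ are vertical. Suppose instead that infinitely many are horizontal. Shrink so that $X$ and $Y$ are affine and smooth over $\ZZ$. By Lemmas \ref{L: vertical} and \ref{L: pencils}(3), applied to $X$, the following hold now and after any further shrinking:
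\begin{enumerate}
\item[(a)] The members of $\cS$ are pairwise disjoint and cover the closed points of $Y$.
\item[(b)] A prime divisor of $Y$ outside $\cS$ meets almost all members of $\cS$.
\end{enumerate}
A horizontal member of $\cS$ meets almost all vertical prime divisors of $Y$, again by Lemma \ref{L: vertical}. So by (a), almost all members of $\cS$ are horizontal.

Choose a prime number $q$ such that $\Phi\{q=0\}$ has a horizontal component, and apply Corollary \ref{C: torsion} with $f=q$. Since $\cT(q)\doteq\cV(X)$, we get a non-constant $g$ which is a root of unity on almost all members of $\cS$. After shrinking, $g:Y\to\mathbb G_{m,\ZZ}$ is a flat morphism and $\cS\subset\cT(g)$. By flatness, every $P\in\cT(g)$ is horizontal. Let $n(P)$ be the order of $g$ on $P$. At a closed point $z\in P$ of residue characteristic $r$, the order of $g(z)$ is the prime-to-$r$ part of $n(P)$.

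Take $Q\in\cS$, put $m=n(Q)$, and choose a closed point $z\in Q$ of residue characteristic $p\nmid m$. Modulo $p$, the $mp$-th cyclotomic polynomial is a power of the $m$-th. So $z$ lies on some $Q'\in\cT(g)$ with $n(Q')=mp$. By (a), $Q'\notin\cS$. By (b), $Q'$ meets almost all $P\in\cS$. For each such $P$, the integers $n(P)$ and $mp$ agree away from a single prime. Hence the number of distinct prime factors of $n(P)$ is bounded as $P$ ranges over $\cS$.

By (a), the same bound holds for the order of $g(z)$ at every closed point $z$ of $Y$. But $g$ has open image, so it takes almost all values in $\bar{\mathbb F}_p^\times$. The orders of these have arbitrarily many prime factors, a contradiction.
\end{proof}

\section{A Relic on Closed Points}\label{S: relic}

\begin{assumption}\label{A: geometric}
\textbf{In Sections \ref{S: relic} and \ref{S: field}, $X$ and $Y$ are geometric and smooth. The fields $k$ and $l$ are perfect, and are algebraically closed in $K$ and $L$, respectively.}
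\end{assumption}

For geometric $X$ and $Y$ this can always be arranged. Replace $X$ by the reduced scheme underlying $X\otimes k^{\perf}$, shrink, and enlarge $k$; then do the same for $Y$. This does not change $\bK$ and $\bL$, and changes pencils by only finitely many members. Note that $k$ and $l$ are infinite.

We first show that closed points detect graphs of isomorphisms.

\begin{lemma}\label{L: closed points}
Let $C,C'$ be smooth projective geometrically connected curves over $l$.
\begin{enumerate}
\item Let $\Gamma\subset C\times C'$ be an integral curve dominating both factors. Suppose that, on a dense open subset of $\Gamma$, two closed points have the same image in $C$ if and only if they have the same image in $C'$. Then $\Gamma$ is the graph of an $l$-isomorphism $C^{\perf}\to C'^{\perf}$.
\item An $l$-automorphism of $C^{\perf}$ which fixes almost all closed points is the identity.
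\end{enumerate}
\end{lemma}
\begin{proof}
Both parts use the following observation. Let $\Gamma_0\subset\mathbb A^N_l$ be a curve, with $N\geq 2$, and let $B\subset\Gamma_0\times\Gamma_0$ be closed of dimension at most one. Then $\Gamma_0$ has a closed point such that no two distinct geometric points above it form a pair in $B$. Indeed, the hyperplanes containing such a pair form a family of dimension at most $1+(N-2)<N$. As $l$ is infinite, some $l$-rational hyperplane outside this family meets $\Gamma_0$. Any closed point of the intersection will do.

(1) It is enough to show that both projections are purely inseparable, and by symmetry we consider $\Gamma\to C$. Suppose its separable degree exceeds one. Then for almost all geometric points $(u,v)$ of $\Gamma$ there is a point $(u,v')\in\Gamma$ with $v'\neq v$. By hypothesis $v'=\tau v$ for some $\tau\in\operatorname{Gal}(\bar l/l)$. So the distinct conjugate points $(u,v)$ and $(\tau u,\tau v)$ form a pair in
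$$B=\{((u,v),(u_1,v_1))\in\Gamma\times\Gamma:(u,v_1)\in\Gamma\}.$$
This set is finite over $\Gamma$, so we contradict the observation.

(2) Otherwise the automorphism sends almost every geometric point to a different conjugate point. Apply the observation with $B$ its graph.
\end{proof}

\begin{definition}
Let $\sigma:k\to l$ be a field embedding. We call $f'\in\bL$ a \textit{$\sigma$-transform} of $f\in\bK$ if there is a dense open set $U\subset X$ such that
$$f'(\Phi z)=\sigma(f(z))\quad\text{for all closed points }z\in U\text{ with }f(z)\in k.$$
\end{definition}

The points with $f(z)\in k$ are dense, so $f$ has at most one $\sigma$-transform. If $f$ is non-constant, then so is $f'$.

\begin{definition}
A \textit{frame} is a pair $x,y\in K$, algebraically independent over $k$, such that on some dense open set, almost all closed fibers of each of the functions
$$f_1=x,\qquad f_2=y,\qquad f_3=x+y,\qquad f_4=x/y$$
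are irreducible.
\end{definition}

\begin{lemma}\label{L: frames}
Any algebraically independent pair $x,y\in K$ becomes a frame after an invertible affine change of coordinates over $k$.
\end{lemma}
\begin{proof}
Let $x,y$ be regular on the dense open set $U$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, the lines of $\mathbb A^2$ with geometrically irreducible preimage in $U$ include a dense open subset $G$ of the dual plane. Choose three distinct $k$-lines in $G$ through a common point of $\mathbb A^2$, and coordinates in which they are $x=0$, $y=0$ and $x+y=0$. Each of the four families of lines $f_i=c$ has a member in $G$, so almost all of its members lie in $G$.
\end{proof}

A frame gives the relic described in the introduction. It consists of four copies of the line, with the relation saying that four fibers have a common point. The next proposition is the isomorphism theorem for this relic. In the proof, the field defined by the relic appears as the group $\Aff(k)$ of maps $u\mapsto cu+b$ with $c\neq0$.

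\begin{proposition}\label{P: web}
Let $(x,y)$ be a frame. Then there is an embedding $\sigma:k\to l$ such that $x$ and $y$ both have $\sigma$-transforms.
\end{proposition}
\begin{proof}
By Proposition \ref{P: pencils} and Lemma \ref{L: pencils}(1), we can shrink so that the following hold. The functions $x$ and $y$ are units, and $(x,y):X\to\mathbb A^2$ is flat, with open image $\Omega$. For each $i$ there is a dominant morphism $\pi_i:Y\to C_i$ to a smooth projective geometrically connected curve, and $\Phi$ carries the non-empty closed fibers of $f_i$ to those of $\pi_i$. Thus on closed points we have
$$\pi_i\circ\Phi=\phi_i\circ f_i,$$
where $\phi_i$ is a bijection between cofinite sets of closed points of $\mathbb A^1_k$ and of $C_i$.

\begin{claim}\label{C: leaf}
Let $(i,j,m)$ be one of $(1,3,2)$, $(1,4,2)$, $(2,1,3)$, and let $c\in k$ be a value of $f_m$. Then there is an $l$-isomorphism $\theta:C_i^{\perf}\to C_j^{\perf}$ such that $\pi_j=\theta\circ\pi_i$ on the closed points of $\Phi\{f_m=c\}$.
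\end{claim}
\begin{proof}
On $\{f_m=c\}$, the functions $f_i$ and $f_j$ are non-constant and differ by an element of $\Aff(k)$. So on the irreducible set $\Phi\{f_m=c\}$, the maps $\pi_i$ and $\pi_j$ are non-constant and identify the same pairs of closed points. Its image in $C_i\times C_j$ therefore contains no non-empty open set. So the closure of this image is a curve, and Lemma \ref{L: closed points}(1) applies.
\end{proof}

For each value $v\in k$ of $y$, the claim gives isomorphisms $A_v$ and $M_v$ with
\begin{equation}\label{E: AM}
\phi_3(u+v)=A_v\phi_1(u),\qquad \phi_4(u/v)=M_v\phi_1(u)
\end{equation}
for every closed point $u$ such that $(u,v)\in\Omega$.

Consider those $\gamma\in\Aff(k)$ for which some $\theta(\gamma)\in\Aut_l(C_1^{\perf})$ satisfies $\phi_1\circ\gamma=\theta(\gamma)\circ\phi_1$ at almost all closed points. They form a subgroup. By Lemma \ref{L: closed points}(2), $\theta(\gamma)$ is unique, so $\theta$ is a homomorphism. By \eqref{E: AM},
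\begin{equation}\label{E: theta}
\theta(u\mapsto u+v-v')=A_{v'}^{-1}A_v,\qquad \theta(u\mapsto uv'/v)=M_{v'}^{-1}M_v.
\end{equation}
Here $v$ and $v'$ range over a cofinite subset of $k$, so $\theta$ is defined on all of $\Aff(k)$. It is injective because $\phi_1$ is.

\begin{claim}\label{C: field}
There are an identification $C_1=\mathbb P^1_l$ and an embedding $\sigma:k\to l$ such that $\theta$ sends $u\mapsto cu+b$ to $w\mapsto\sigma(c)w+\sigma(b)$.
\end{claim}
\begin{proof}
In characteristic $p$, every finite purely inseparable extension of one-variable function fields over the perfect field $l$ is given by a power of Frobenius. So an $l$-automorphism of $l(C_1)^{\perf}$ carries $l(C_1)$ onto $l(C_1)^{p^n}$ for a unique $n\in\ZZ$. This defines a homomorphism $\delta:\Aff(k)\to\ZZ$, and $\theta$ maps its kernel $G$ into $\Aut_l(C_1)$. In characteristic zero put $G=\Aff(k)$. In both cases $G$ contains the translations, which are commutators. It also contains infinitely many dilations, because the multiplicative group of an infinite field is not finitely generated. So $G$ is solvable and has no abelian subgroup of finite index.

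It follows that $C_1$ has genus zero, and that the Zariski closure of $\theta(G)$ in $\operatorname{PGL}_2(\bar l)$ is a Borel subgroup. The unique fixed point of this subgroup is Galois invariant, hence rational. Identify $C_1$ with $\mathbb P^1_l$ so that this point is $\infty$. The translations form the derived subgroup of $G$, so translation by $b$ goes to translation by $\sigma(b)$, for an additive injection $\sigma:k\to l$. In particular $k$ and $l$ have the same characteristic. If this is $p>0$, then $k^\times$ is $p$-divisible, so $\delta$ is trivial. Thus $G=\Aff(k)$ in all cases.

Rescale so that $\sigma(1)=1$. If $\beta(c)$ is the linear coefficient of $\theta(u\mapsto cu)$, then conjugating translations gives $\sigma(cb)=\beta(c)\sigma(b)$. So $\beta=\sigma$ on $k^\times$, and $\sigma$ is a field embedding. The images of the non-trivial dilations commute, and each has one finite fixed point. So they share this point, and we move it to $0$.
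\end{proof}

Now let $u,u'\in k$ be values of $x$. We can find $v,v'\in k$ with $(u,v),(u',v')\in\Omega$ and $u+v=u'+v'$. We can find another such pair with $u/v=u'/v'$. By \eqref{E: AM}, \eqref{E: theta} and Claim \ref{C: field}, we get equalities of closed points
$$\phi_1(u)+\sigma(u'-u)=\phi_1(u')=\sigma(u'/u)\cdot\phi_1(u).$$
As $\phi_1$ is injective, $\phi_1(u)\neq\infty$. The equalities say that the finite set of geometric points above $\phi_1(u)$ is stable under the dilation with center $\sigma(u)$ and ratio $\sigma(u'/u)$. There are infinitely many choices of $u'$, so $\phi_1(u)$ is the rational point $\sigma(u)$. Thus $\pi_1$, viewed as a function, is a $\sigma$-transform of $x$.

Finally, fix a value $c\in k$ of $x+y$. Claim \ref{C: leaf} gives an $l$-isomorphism $B:C_2^{\perf}\to C_1^{\perf}$ with $B\phi_2(v)=\phi_1(c-v)=\sigma(c)-\sigma(v)$ for almost all $v\in k$. So $\sigma(c)-B\circ\pi_2$ is a $\sigma$-transform of $y$.
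\end{proof}

\section{The Function Field}\label{S: field}

We keep Assumption \ref{A: geometric}, and assemble the transforms into a field isomorphism. Let $\Fr$ be the Frobenius map in positive characteristic, and the identity in characteristic zero. If $f'$ is a $\sigma$-transform of $f$, then $\Fr^n(f')$ is a $\Fr^n\sigma$-transform of $f$.

\begin{lemma}\label{L: frobenius}
If a non-constant $f$ has both a $\sigma$-transform and a $\tau$-transform, then $\tau=\Fr^n\sigma$ for some $n\in\ZZ$.
\end{lemma}
\begin{proof}
The two transforms are both constant on the images of infinitely many fibers of $f$. By Lemma \ref{L: pencils}(2), they satisfy a non-zero polynomial relation $Q$ over $l$. So $Q(\sigma a,\tau a)=0$ for almost all $a\in k$. After multiplying $Q$ by linear factors, this holds for all $a$. By Artin's theorem \cite[VI, Theorem 12.1]{La}, algebraically dependent additive maps into a field satisfy a non-zero additive polynomial. So there is a non-trivial linear relation among the embeddings $\Fr^i\sigma$ and $\Fr^j\tau$ (between $\sigma$ and $\tau$, in characteristic zero). By linear independence of characters, two of them coincide. In positive characteristic the $\Fr^i\sigma$ are distinct, since $k$ is infinite, and so are the $\Fr^j\tau$. The lemma follows.
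\end{proof}

\begin{lemma}\label{L: operations}
Let $x,y\in K$ be algebraically independent, with $\sigma$-transforms $x',y'$. Let $r\in k[u,v]$ be $uv$ or a polynomial of degree one. Then $r^\sigma(x',y')$ is a $\sigma$-transform of $r(x,y)$.
\end{lemma}
\begin{proof}
Choose $U$ witnessing both transforms, such that $(x,y):U\to\mathbb A^2$ is flat, $r(x,y)$ is a unit on $U$, and $x',y'$ are regular on $\Phi(U)^{\perf}$. Let $a\in k^\times$, and let $P$ be a component of $\{r(x,y)=a\}$ in $U$. By flatness, $P$ dominates the irreducible curve $r=a$, whose $k$-points are dense. So the closed points of $P$ at which $x$ and $y$ take values in $k$ are dense in $P$. At their images, $r^\sigma(x',y')$ equals $\sigma(a)$. Hence it equals $\sigma(a)$ on all of $\Phi(P)$.
\end{proof}

\begin{proposition}\label{P: field}
There is a field isomorphism $\iota:\bK\to\bL$ with $\iota(k)=l$, such that $\Phi\cF(f)\doteq\cF(\iota f)$ for every non-constant $f$.
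\end{proposition}
\begin{proof}
By Lemma \ref{L: frames}, Proposition \ref{P: web} and Lemma \ref{L: operations}, any two algebraically independent elements of $K$ have transforms for a common embedding. Fix a non-constant $x$ with a $\sigma$-transform. By Lemma \ref{L: frobenius}, every $y$ independent of $x$ has a $\sigma$-transform. Repeating this with such a $y$ in place of $x$, we see that every $f\in K$ has a $\sigma$-transform $\iota f$. For $f\in k$ it is $\sigma(f)$.

The identities $\iota(f+g)=\iota f+\iota g$ and $\iota(fg)=\iota f\cdot\iota g$ are clear if $f$ or $g$ is constant, and hold by Lemma \ref{L: operations} if $f$ and $g$ are independent. In the remaining case, choose $y$ independent of $f$, and hence of $g$. Then
$$\iota(f+g)+\iota y=\iota(f+g+y)=\iota f+\iota(g+y)=\iota f+\iota g+\iota y,$$
and likewise for products. So $\iota$ is a field embedding. It extends uniquely to $\bK$, and the extension still sends each element to its $\sigma$-transform.

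In the same way, $\Phi^{-1}$ gives $\tau:l\to k$ and $\iota':\bL\to\bK$. With respect to the identity homeomorphism of $X$, the element $\iota'\iota f$ is a $\tau\sigma$-transform of $f$, and $f$ is an $\operatorname{id}$-transform of itself. By Lemma \ref{L: frobenius} and the uniqueness of transforms, $\iota'\iota$ is a power of $\Fr$. So $\iota$ and $\sigma$ are isomorphisms.

Finally, $\iota f$ is constant on infinitely many members of $\Phi\cF(f)$. By Proposition \ref{P: pencils} and Lemma \ref{L: pencils}(2), it follows that $\Phi\cF(f)\doteq\cF(\iota f)$.
\end{proof}

\section{The Proof of Theorem \ref{T: schemes}}

We now drop Assumption \ref{A: geometric}. So far we have freely discarded closed sets, and it remains to recover them. Write $\cG(f)=\cF(f)$ on a geometric scheme, and $\cG(f)=\cT(f)$ on an arithmetic one.

\begin{definition}
A set $\cP$ of prime divisors \textit{accumulates on} a prime divisor $D$ if the union of the sets $P\cap D$, for $P\in\cP\setminus\{D\}$, is dense in $D$.
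\end{definition}

This is a topological condition. Since $D$ is irreducible, it is unaffected by changing finitely many members of $\cP$, or by passing to an open set that meets $D$.

\begin{lemma}\label{L: accumulate}
Let $D\subset X$ be a prime divisor, and let $f\in\bK$ be non-constant.
\begin{enumerate}
\item If $f$ has a non-constant residue at some $v\in\operatorname{Val}(D)$, then $\cG(f)$ accumulates on $D$.
\item If $v(f)>0$ for all $v\in\operatorname{Val}(D)$, then $\cG(f)$ does not accumulate on $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $f\in K$. Let $\nu:X^\nu\to X$ be the normalization, a finite map.

(1) Let $\tilde D\subset X^\nu$ be the prime divisor of $v$, and work in the open set where $f$ is regular. The closed points of $\tilde D$ at which $f$ is a root of unity are dense in $\tilde D$. Each lies on a component of some $\{f^n=1\}$, and this component is a prime divisor other than $\tilde D$. Almost all such components map onto members of $\cT(f)\setminus\{D\}$. So $\cT(f)$ accumulates on $D$, and $\cT(f)\subset\cG(f)$.

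(2) After shrinking $X$ around the generic point of $D$, the function $f$ is regular on $X^\nu$ and vanishes on $\nu^{-1}(D)$. Almost every $P\in\cG(f)$ is the image of a prime divisor of $X^\nu$ on which $f$ is a root of unity, or a non-zero element algebraic over a ground field. In either case $f$ has no zero on that divisor, so $P\cap D=\emptyset$.
\end{proof}

\begin{proposition}\label{P: extend}
Suppose $X$ and $Y$ are large. Let $\iota:\bK\to\bL$ be an isomorphism, and let $M$ be a proper subfield of $\bK$. Suppose that for every $f\notin M$, both $f$ and $\iota f$ are non-constant, and $\Phi\cG(f)\doteq\cG(\iota f)$. Then $\Phi$ lifts to an isomorphism $\widehat X\to\widehat Y$ whose pullback on functions is $\iota^{-1}$.
\end{proposition}
\begin{proof}
Identify $\bK$ with $\bL$ by $\iota$. We claim that $\operatorname{Val}(D)=\operatorname{Val}(\Phi D)$ for every prime divisor $D$. If not, by symmetry we may assume there is $v\in\operatorname{Val}(D)\setminus\operatorname{Val}(\Phi D)$. Since $X$ is large, the residue field of $v$ has a non-constant element. All these valuations have rank one. So by weak approximation there is $f$ with non-constant residue at $v$, and with $w(f)>0$ for all $w\in\operatorname{Val}(\Phi D)$.

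We can add to $f$ any element which has positive value at all of these valuations. Such elements generate $\bK$ as a field, so we can arrange that $f\notin M$. By Lemma \ref{L: accumulate}, $\cG(f)$ accumulates on $D$, while $\cG(\iota f)$ does not accumulate on $\Phi D$. This contradiction proves the claim.

For a non-empty open set $U\subset X$, the ring $\cO(\widehat U)$ is the intersection of the valuation rings of all $v\in\operatorname{Val}(D)$, as $D$ ranges over the prime divisors meeting $U$. So $\cO(\widehat U)=\cO(\widehat{\Phi U})$. When $\Phi U$ is affine, this equality gives a morphism $\widehat U\to\widehat{\Phi U}$. These morphisms agree at the generic point, so they glue to a morphism $\Psi:\widehat X\to\widehat Y$. The same construction for $\Phi^{-1}$ gives an inverse. Thus $\Psi(\widehat U)=\widehat{\Phi U}$ for every open $U$. Since points are distinguished by the open sets containing them, $\Psi$ lifts $\Phi$.
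\end{proof}

\begin{proof}[Proof of Theorem \ref{T: schemes}]
The schemes $X$ and $Y$ have the same dimension, which is at least $2$. If one were geometric and the other arithmetic, we would contradict Proposition \ref{P: pencils}, applied with the geometric one as the target. So they are of the same kind, and both are large.

Suppose first that they are geometric. Take $\iota$ from Proposition \ref{P: field}. Proposition \ref{P: extend}, with $M$ the field of constants, gives the lift.

For uniqueness, let $j$ be the automorphism of $\bK$ given by an automorphism of $\widehat X$ that lifts the identity. We may adopt Assumption \ref{A: geometric}. Then $j$ preserves every local ring of $\widehat X$, so $j(k)$ is a subfield of $\cO(\widehat X)$. A non-constant $f\in j(k)$ would take a root of unity as a value, making some $f^n-1$ a non-zero non-unit. So $j(k)\subset k$. Now $j(f)$ is a $j|_k$-transform of $f$ for every $f$, with respect to the identity of $X$. By Lemma \ref{L: frobenius} and the uniqueness of transforms, $j$ is a power of $\Fr$.

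Now suppose $X$ and $Y$ are arithmetic. There are pencils $\cP$ on $X$ and $\cQ$ on $Y$ with $\Phi\cP\doteq\cQ$. This follows from Proposition \ref{P: mixed} if both are flat over $\ZZ$, and otherwise from Proposition \ref{P: pencils} applied to $\Phi$ or $\Phi^{-1}$. On suitable normal open sets $U$ and $\Phi U$, the two pencils correspond exactly. Each consists there of the components of the closed fibers of a morphism to $\Spec\ZZ$ or to an affine line.

Let $X_1$ and $Y_1$ be the generic fibers of these morphisms. They are the subspaces of points lying on no member of the pencil, so $\Phi$ restricts to a homeomorphism $X_1\to Y_1$. Both are normal geometric varieties of dimension at least $2$. By the geometric case, there is an isomorphism $\iota:\bK\to\bL$ which matches the valuation of each prime divisor of $X_1$ with that of its image. It also carries the field $M\subset\bK$ of constants of $X_1$ onto that of $Y_1$.

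Let $f\notin M$. By Lemma \ref{L: pencils}(2), almost all members of $\cT(f)$ meet $X_1$, and almost all members of $\cT(\iota f)$ meet $Y_1$. Hence $\Phi\cT(f)\doteq\cT(\iota f)$, and Proposition \ref{P: extend} gives the lift. Any lift restricts to a lift $\widehat X_1\to\widehat Y_1$, so uniqueness follows from the geometric case.
\end{proof}

Koll\'ar's conjecture \cite[Conjecture 3]{Ko} is stated for seminormal varieties. We can now say to what extent it holds.

\begin{corollary}\label{C: kollar}
Let $X$ and $Y$ be geometrically irreducible varieties of dimension at least $2$ over fields $k$ and $l$, where $l$ has characteristic zero. Assume either that $X$ and $Y$ are normal, or that they are seminormal and $k$ and $l$ are algebraically closed. Then every homeomorphism $X\to Y$ is the composite of a field isomorphism $k\to l$ and an isomorphism of $l$-varieties.
\end{corollary}
\begin{proof}
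As $Y$ is large, the homeomorphism lifts to an isomorphism of the normalizations. By Proposition \ref{P: field}, the lift carries $k$ onto $l$. This settles the normal case. In the other case, the regular functions on an open subset of a seminormal variety are the regular functions on its normalization that are constant on the closed fibers of the normalization map. The lift respects these fibers, so it descends.
\end{proof}

\begin{example}
The seminormal statement fails over general fields, for a simple reason. The ring $\{h\in\mathbb R[x,y]:h(i,0)\in\mathbb R\}$ defines a seminormal, geometrically irreducible surface over $\mathbb R$. Its normalization is $\mathbb A^2_{\mathbb R}$. The normalization map only enlarges one residue field, so it is a homeomorphism, although the surface is not normal.
\end{example}

\section{Dimension Two and the Proof of Theorem \ref{T: rings}}\label{S: two}

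It remains to treat the dimensions in which nothing can be reconstructed. We use Wiegand's axioms.

\begin{fact}[\cite{Wi}]\label{F: axioms}
A countable partially ordered set of dimension $2$ with a least element is isomorphic to $\Spec\ZZ[x]$ if and only if the following hold:
\begin{enumerate}
\item Each element of height one lies below infinitely many elements.
\item Two distinct elements of height one have finitely many common upper bounds.
\item Let $\Sigma$ and $T$ be finite sets of elements of height one and two, respectively. Then some $e$ of height one lies below every element of $T$, and every common upper bound of $e$ and a member of $\Sigma$ belongs to $T$.
\end{enumerate}
\end{fact}

\begin{proposition}\label{P: two}
If $R$ is a two-dimensional finitely generated domain, then $\Spec R$ is order isomorphic to $\Spec\ZZ[x]$.
\end{proposition}
\begin{proof}
By Fact \ref{F: wiegand intro}, we may assume $R$ has characteristic zero. The ring $R$ is countable, noetherian and Jacobson, and all its maximal ideals have height two. So only (3) needs proof.

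Choose a non-zero non-unit $g\in R$ which vanishes on the curves in $\Sigma$, and on the fibers of $\Spec R\to\Spec\ZZ$ that meet $T$. Let $Z$ be the reduced scheme $\{g=0\}$. Its normalization is a disjoint union of spectra of rings of $S$-integers in global fields, and the quotient by the conductor is finite. So $\operatorname{Pic}(Z)$ is finite. Each point of $T$ is the support of an effective Cartier divisor on $Z$. Hence there is $f\in R$ with $\{f=0\}\cap Z=T$. After adding a multiple of $g$ to $f$, we may assume that $f/g$ is transcendental over $\QQ$.

By Fact \ref{F: arithmetic}(1), there is $a\in\ZZ$ such that $f/g$ takes the value $a$ at exactly one point of $\Spec(R[1/g]\otimes\QQ)$. The divisor $\{f=ag\}$ meets $Z$ exactly in $T$, so none of its components lies in $Z$. It therefore has exactly one horizontal component $E$. A vertical component through a point of $T$ would lie in $Z$, so $T\subset E$. Thus the generic point of $E$ satisfies (3).
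\end{proof}

\begin{proof}[Proof of Theorem \ref{T: rings}]
The closed subsets of a noetherian spectrum are the finite unions of the sets $\{\mathfrak q:\mathfrak q\supset\mathfrak p\}$, so an order isomorphism is a homeomorphism. If $X=\Spec R$ is normal, then $\widehat X=\Spec R^{\perf}$. So (1) follows from Theorem \ref{T: schemes}.

For (2), the spectrum is a point in dimension zero. In dimension one it is a generic point below a countably infinite set of closed points. Dimension two is Proposition \ref{P: two}.
\end{proof}

\end{document}
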